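\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6truecm]{geometry}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}

\title[Sharp Sobolev inequalities for Dirac operators]{Optimal potentials and sharp Sobolev inequalities for Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best constant in the conformally invariant inequality $\|\sigma\cdot\nabla\varphi\|_{3/2}\ge \cS\,\|\varphi\|_3$ for spinors on $\R^3$, a problem raised by Frank and Loss. Its value is $(18\pi)^{1/3}$, and we find all the extremals. In the plane we obtain the best constant for every exponent, and thus the norm of the Cauchy transform from $L^q$ to $L^{2q/(2-q)}$ for all $1<q<2$. We also restate these questions as optimization problems for a pair of potentials.
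\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}
Let $N\in\{2,3\}$ and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. The massless Dirac operator
\[
D=-i\sum_{j=1}^N\sigma_j\,\partial_j
\]
acts on functions $\varphi:\R^N\to\C^2$. For $1<q<N$ and $q^*=Nq/(N-q)$, it satisfies the Sobolev inequality
\begin{equation}\label{sob}
\|D\varphi\|_{q}\ge \cS\,\|\varphi\|_{q^*},\qquad \mbox{for every } \varphi\in L^{q^*} \mbox{ with } D\varphi\in L^q.
\end{equation}
Our purpose is to compute the best constant $\cS$. If $\varphi$ is a real function $u$ times a constant unit spinor, then $|D\varphi|=|\nabla u|$. Hence $\cS$ does not exceed the scalar constant of Aubin \cite{Au} and Talenti \cite{Ta}. The difficulty is the lower bound: $|D\varphi|$ does not control $|\nabla|\varphi||$, so symmetrization does not apply.

The conformally invariant case $N=3$, $q=3/2$ appears in the work of Frank and Loss \cite{FL1} on zero modes of magnetic Dirac operators. They proved in \cite{FL2} that extremals exist. The expected extremal was the Loss--Yau spinor \cite{LY}
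\[
(1+|x|^2)^{-3/2}\,(1+i\,\sigma\cdot x)\,\xi,\qquad \xi\in\C^2,
\]
which corresponds to a Killing spinor on the sphere and gives the value $\frac32\,(2\pi^2)^{1/3}\simeq 4.054$. This spinor is optimal in the related inequalities of Hijazi \cite{Hi} and of Frank and Loss \cite{FL3}. However, Wang and Zhang \cite{WZ} showed that for \eqref{sob} it is not even a local minimizer. To the best of our knowledge, the value of $\cS$ has remained unknown.

Our results on potentials (Proposition \ref{prop:pot} and Theorem C) involve the mechanism used for Schr\"odinger energies by Buttazzo, Gerolin, Ruffini and Velichkov \cite{BGRV} and by Brasco and Buttazzo \cite{BB}. There, H\"older's inequality converts an optimization problem over potentials into a semilinear problem. Its equality cases express the optimal potential as a power of the state function, and its stability gives the stability of that potential (see also Carlen, Frank and Lieb \cite{CFL}). Two classes are treated in \cite{BB}: summable potentials, and potentials with summable reciprocal. Both appear here, as the weights $W$ and $1/V$ in the quotient
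\[
\int \frac{|D\varphi|^2}{V}\,dx\ \Big/\int W\,|\varphi|^2\,dx.
\]
This turns \eqref{sob} into the problem of finding the smallest pair $(V,W)$ for which
\begin{equation}\label{lin}
D\varphi=V\chi,\qquad D\chi=W\varphi
\end{equation}
has a nontrivial solution. Other optimal potential problems for Dirac operators are studied in \cite{DGPV}, and more recently in \cite{AQ,GV}.

\subsection{Main results}
The first theorem solves the problem of Frank and Loss.

\begin{theoA}[Dimension three]
For every $\varphi\in L^3(\R^3;\C^2)$ with $D\varphi\in L^{3/2}$ we have
\[
\|D\varphi\|_{3/2}\ge (18\,\pi)^{1/3}\,\|\varphi\|_3 .
\]
Equality holds if and only if $\varphi$ is one of the functions
\begin{equation}\label{estremali}
\frac{\xi}{\lambda+|x-x_1|^3},\qquad \frac{\sigma\cdot(x-x_0)\,\xi}{\lambda+|x-x_0|^3},\qquad \frac{\sigma\cdot(x-x_0)\,\xi}{\lambda\,|x-x_1|^3+|x-x_0|^3},
\end{equation}
with $\xi\in\C^2$, $\lambda>0$ and $x_0\neq x_1\in\R^3$.
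\end{theoA}

Thus $\cS\simeq 3.838$ is exactly the Aubin--Talenti constant, and the extremals are the conformal images of the scalar ones. In the plane we can treat all exponents. We write $2\,\bar\partial=\partial_1+i\,\partial_2$.

\begin{theoB}[Dimension two]
Let $1<q<2$, $a=2-2/q$ and $b=2/q-1$. For every $u\in L^{q^*}(\R^2;\C)$ with $\bar\partial u\in L^q$ we have
\[
\|2\,\bar\partial u\|_q\ge \cS\,\|u\|_{q^*},\qquad \cS=2\,\pi\left(\frac{a^b\,b^a\,\min\{a,b\}}{\sin(\pi a)}\right)^{1/2}.
\]
Equality holds for $u=(1+|z|^{q'})^{-b}$ if $q\ge 4/3$, and for $u=\bar z\,(1+|z|^{q^*})^{-b}$ if $q\le 4/3$. The same number is the best constant in \eqref{sob} for $N=2$.
\end{theoB}

Equivalently, the Cauchy transform $F\mapsto F*(\pi z)^{-1}$ has norm $2/\cS$ from $L^q$ to $L^{q^*}$. For $q=4/3$ this norm is $2/\pi$. In terms of potentials, Theorem A gives the following.

\begin{theoC}[Optimal potentials]
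Let $V,W\in L^3(\R^3)$ be nonnegative and suppose that \eqref{lin} has a nontrivial solution in $L^3\times L^3$. Then
\[
\|V\|_3\,\|W\|_3\ge(18\,\pi)^{2/3},
\]
with equality for $V=3\,|x|/(1+|x|^3)$ and $W=3/(1+|x|^3)$. Moreover, let $(V_j,W_j)$ be a sequence of such pairs with $\|V_j\|_3=\|W_j\|_3\to(18\,\pi)^{1/3}$. Up to a subsequence, translations and dilations, it converges in $L^3\times L^3$ to $(|D\varphi|^{1/2},|\varphi|)$, with $\varphi$ as in \eqref{estremali}.
\end{theoC}

If $V=W$, the sharp bound is the larger one given by the Loss--Yau spinor \cite{Hi,FL3}. Allowing two different potentials thus changes the optimizer.

We point out what is not proved here. We do not treat $N\ge4$, nor the other exponents for $N=3$. The stability statement of Theorem C comes without a rate.

\subsection{Plan of the paper}
Section \ref{sec:prel} contains the notation and a compactness lemma. In Section \ref{sec:pot} we identify the optimal potentials and derive some pointwise identities for their state functions. Theorem B is proved in Section \ref{sec:2d}, by a weighted variant of the Gauss--Bonnet argument behind B\"ar's inequality \cite{Ba}. Theorems A and C are proved in Section \ref{sec:3d}. There we integrate the divergence of a sum of three vector fields: the first adapts Hijazi's conformal argument \cite{Hi}, while the other two are designed for the present problem. The one-variable inequalities needed for this are proved in the Appendix.

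\section{Preliminaries}\label{sec:prel}

We endow $\C^2$ with the \emph{real} scalar product $\langle\cdot,\cdot\rangle$. We set $c_j=-i\,\sigma_j$ and $c(v)=\sum_j v_j\,c_j$ for $v\in\R^N$. The $c_j$ are skew-symmetric and
\[
c_i\,c_j=-\delta_{ij}+\sum_k\varepsilon_{ijk}\,c_k .
\]
Thus $D=\sum_j c_j\,\partial_j$ is symmetric and $D^2=-\Delta$. We treat two cases together:
\begin{itemize}
\item $N=3$, $q=3/2$ and $\mathbb{S}_+=\mathbb{S}_-=\C^2$;
\item $N=2$, $1<q<2$, $\mathbb{S}_+=\C\times\{0\}$ and $\mathbb{S}_-=\{0\}\times\C$.
\end{itemize}
In both cases $D$ exchanges functions with values in $\mathbb S_+$ and in $\mathbb S_-$. In the second one, $|D(u,0)|=2\,|\bar\partial u|$. We set
\[
\alpha=q',\qquad \beta=q^*,\qquad \mbox{so that}\qquad \alpha,\beta>2,\qquad \frac1\alpha+\frac1\beta=1-\frac1N.
\]
The operator $K=D\,(-\Delta)^{-1}$ is the convolution with a constant multiple of $c(x)/|x|^N$. For $1<r<N$ it is bounded from $L^r$ to $L^{r^*}$ by the Hardy--Littlewood--Sobolev inequality, and $\|\nabla KF\|_r\le C\,\|F\|_r$ by Calder\'on--Zygmund theory. The operators
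\[
K:L^{\alpha'}(\R^N;\mathbb S_-)\to L^\beta(\R^N;\mathbb S_+),\qquad K:L^{\beta'}(\R^N;\mathbb S_+)\to L^\alpha(\R^N;\mathbb S_-)
\]
are adjoint to each other. From now on $1/\cS$ denotes their common norm. If $\varphi\in L^\beta$ and $D\varphi\in L^q$, then $\varphi=KD\varphi$ by Liouville's theorem. So $\cS$ is the best constant in \eqref{sob} for $\mathbb S_+$-valued functions.

We will use the stability of H\"older's inequality in the following form, for $1<r<\infty$:
\begin{equation}\label{holder}
\|u_j\|_r\le1,\quad \|v\|_{r'}=1,\quad \int\langle u_j,v\rangle\to1\qquad\Longrightarrow\qquad u_j\to|v|^{r'-2}\,v\ \mbox{ in }L^r.
\end{equation}
This follows from uniform convexity. Explicit rates are in \cite[Theorem 3.1]{CFL}.

The next proof follows Lieb \cite{Li}, with the passage to the adjoint problem used by Frank and Lieb \cite{FLi}. For $N=3$ see also \cite{FL2}.

\begin{lm}\label{lm:comp}
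Let $\|F_j\|_q\le1$ and $\|KF_j\|_\beta\to1/\cS$. Up to a subsequence, translations and norm-preserving dilations, $F_j$ converges in $L^q$.
\end{lm}

\begin{proof}
The functions $\varphi_j=KF_j$ have gradients bounded in $L^q$ and do not tend to $0$ in $L^{q^*}$. By the concentration theorem for the Sobolev embedding \cite{So}, after translations and dilations a subsequence converges weakly and almost everywhere to a nonzero function. Hence
\[
G_j=\|\varphi_j\|_\beta^{1-\beta}\,|\varphi_j|^{\beta-2}\varphi_j
\]
has unit norm in $L^{\beta'}$ and converges, weakly and almost everywhere, to some $G\neq0$. By Rellich's theorem we may assume that $KG_j\to KG$ almost everywhere. Moreover,
\[
\|KG_j\|_\alpha\ge\int\langle KG_j,F_j\rangle=\|\varphi_j\|_\beta\to 1/\cS.
\]
Let $\mu=\|G\|_{\beta'}^{\beta'}\in(0,1]$. The Brezis--Lieb lemma \cite{BL}, applied to $G_j$ and to $KG_j$, gives $1\le\mu^{\alpha/\beta'}+(1-\mu)^{\alpha/\beta'}$. Since $\alpha>\beta'$, we get $\mu=1$ and thus $G_j\to G$ strongly. Then $\int\langle F_j,KG\rangle\to\|KG\|_\alpha$, and we conclude by \eqref{holder}.
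\end{proof}

\section{Optimal potentials}\label{sec:pot}

\subsection{Existence and stability}
By Lemma \ref{lm:comp}, the norm of $K$ is attained at some $F$ with $\|F\|_q=1$. For any such $F$, set $\varphi=KF$ and $\chi=|F|^{q-2}F$. The first variation gives $K(|\varphi|^{\beta-2}\varphi)=\cS^{-\beta}\chi$. After multiplying $\varphi$ and $\chi$ by suitable positive constants, we obtain a solution in $L^\beta\times L^\alpha$ of
\begin{equation}\label{EL}
D\varphi=|\chi|^{\alpha-2}\chi,\qquad D\chi=|\varphi|^{\beta-2}\varphi .
\end{equation}
We call it an \emph{extremal pair}. The symmetry of $K$ gives the first equality below, and the extremality of $\varphi$ gives the second:
\begin{equation}\label{azione}
\int|\varphi|^\beta=\int|\chi|^\alpha=\cS^N.
\end{equation}
Let $p_1=\alpha/(\alpha-2)$ and $p_2=\beta/(\beta-2)$. For nonnegative $V\in L^{p_1}$ and $W\in L^{p_2}$ we define
\[
\mathcal N(V,W)=\big\|W^{1/2}\,K\,V^{1/2}\big\|_{L^2(\R^N;\mathbb S_-)\to L^2(\R^N;\mathbb S_+)}.
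\]

\begin{prop}\label{prop:pot}
The maximum of $\mathcal N(V,W)$ under the constraints $\|V\|_{p_1}=\|W\|_{p_2}=1$ is $1/\cS$. It is attained by the normalizations of
\begin{equation}\label{relazione}
V=|\chi|^{\alpha-2},\qquad W=|\varphi|^{\beta-2},
\end{equation}
for every extremal pair $(\varphi,\chi)$. Up to a subsequence, translations and dilations, every maximizing sequence converges in $L^{p_1}\times L^{p_2}$ to a maximizer of this form.
\end{prop}

\begin{proof}
Let $\|u\|_2=\|v\|_2=1$, $F=V^{1/2}u$ and $G=W^{1/2}v$. H\"older's inequality gives $\|F\|_{\alpha'}\le1$, $\|G\|_{\beta'}\le 1$ and
\begin{equation}\label{catena}
\Big(\int\langle G,KF\rangle\Big)^2\le\int W\,|KF|^2\le\|KF\|_\beta^2\le\cS^{-2}.
\end{equation}
The same chain holds with $\int V|KG|^2\le\|KG\|^2_\alpha$ in the middle. This proves the upper bound.

For the potentials \eqref{relazione}, the operator maps $V^{1/2}\chi$ to $W^{1/2}\varphi$. By \eqref{azione} these functions have the same $L^2$ norm, and $\|V\|_{p_1}\|W\|_{p_2}=\cS^2$. So the bound is attained.

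Along a maximizing sequence, choose $F_j,G_j$ as above with $\int\langle G_j,KF_j\rangle\to1/\cS$. By Lemma \ref{lm:comp} we may assume that $F_j\to F$, and then $G_j\to G$ by \eqref{holder}. The limits $KF$ and $KG$ are multiples of the components of an extremal pair. By \eqref{catena} and its analogue,
\[
\int W_j\,|KF|^2\to\|KF\|_\beta^2,\qquad \int V_j\,|KG|^2\to\|KG\|_\alpha^2 .
\]
Two more applications of \eqref{holder} give the convergence of $W_j$ and $V_j$.
\end{proof}

\subsection{Properties of the state functions}
We fix an extremal pair and write
\[
\Psi=(\varphi,\chi),\qquad f=|\varphi|,\qquad g=|\chi|.
\]
The system \eqref{EL} is invariant under the exchange of $(\varphi,\beta,\mathbb S_+)$ with $(\chi,\alpha,\mathbb S_-)$. So we may and do assume that $\alpha\le\beta$.

\begin{lm}\label{lm:reg}
The function $\Psi$ is of class $C^2$ and tends to $0$ at infinity. Moreover, $f\in L^r$ for every $r>\beta/2$, and $g\in L^r$ for every $r>N/(N-1)$.
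\end{lm}

\begin{proof}
For $|\varepsilon|<1/\beta$, let $\mathcal X_\varepsilon=L^{r_1}\times L^{r_2}$ with $1/r_1=1/\beta+\varepsilon$ and $1/r_2=1/\alpha+\varepsilon$. Split the potentials \eqref{relazione} as $V=V_1+V_2$ and $W=W_1+W_2$. Here $V_1,W_1$ are small in $L^{p_1},L^{p_2}$, while $V_2,W_2$ are bounded with compact support. By the H\"older and Hardy--Littlewood--Sobolev inequalities, the map
\[
\mathcal T(u,v)=\big(K(V_1\,v),\,K(W_1\,u)\big)
\]
is a contraction on both $\mathcal X_0$ and $\mathcal X_\varepsilon$. Since $\alpha,\beta\ge N$, the pair $\Psi-\mathcal T\Psi=(K(V_2\chi),K(W_2\varphi))$ belongs to both spaces. Summing the Neumann series, we get $\Psi\in\mathcal X_\varepsilon$.

Letting $\varepsilon\to-1/\beta$, we find that $f\in L^r$ for all large $r$. Thus $\nabla\chi\in L^r$ for some $r>N$, so $\chi$ is uniformly H\"older continuous and vanishes at infinity. The first equation then gives the same for $\varphi$. Two applications of Schauder estimates yield $\Psi\in C^2$. Finally, letting $\varepsilon\to1/\beta$ gives the stated integrability.
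\end{proof}

Let $\cO=\{f\,g>0\}$. We have $\nabla\varphi=0$ almost everywhere on $\{\varphi=0\}$, and likewise for $\chi$. By \eqref{EL}, the set $\{\Psi\neq0\}\setminus\cO$ is therefore negligible. On $\cO$ we define
\[
\xi=\frac\varphi f,\qquad \eta=\frac\chi g,\qquad A=\frac{g^{\alpha}}{f\,g},\qquad B=\frac{f^{\beta}}{f\,g},
\]
and the vector fields
\[
n_j=\langle c_j\eta,\xi\rangle,\qquad P_j=\langle D\xi,c_j\xi\rangle,\qquad Q_j=\langle D\eta,c_j\eta\rangle .
\]

\begin{lm}\label{lm:id}
On $\cO$ we have
\begin{gather}
\nabla\log f=-A\,n-P,\qquad \nabla\log g=B\,n-Q,\qquad \dv(f\,g\,n)=f^\beta-g^\alpha,\label{id1}\\
\dv P=|D\xi|^2-|\nabla\xi|^2,\qquad \dv Q=|D\eta|^2-|\nabla\eta|^2.\label{id2}
\end{gather}
The fields $f\,g\,n$, $f^2P$ and $g^2Q$ extend to $C^1$ fields on $\R^N$, and the last two are bounded by $C\,|\Psi|\,|\nabla\Psi|$.
\end{lm}

\begin{proof}
By \eqref{EL},
\[
D\xi=A\,\eta-c(\nabla\log f)\,\xi,\qquad D\eta=B\,\xi-c(\nabla\log g)\,\eta .
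\]
Taking the scalar products with $c_j\xi$ and $c_j\eta$ gives the first two identities. Next, $f\,g\,n_j=\langle c_j\chi,\varphi\rangle$, and this field has divergence $\langle D\chi,\varphi\rangle-\langle\chi,D\varphi\rangle$.

We also have $\dv P=-\langle D^2\xi,\xi\rangle+|D\xi|^2$, while $\langle-\Delta\xi,\xi\rangle=|\nabla\xi|^2$ because $|\xi|=1$. Finally, $f^2P_j=\langle D\varphi,c_j\varphi\rangle-\langle\varphi,\partial_j\varphi\rangle$. The same computations apply to $Q$.
\end{proof}

\section{The planar case}\label{sec:2d}

In this section $N=2$. Then $a=2/\alpha$, $b=2/\beta$ and $a+b=1$. Our convention $\alpha\le\beta$ means that $b\le a$ and $\alpha\le4$. We set
\[
\mathsf b=\int_0^1 y^{a-1}(1-y)^{b-1}\,dy=\frac{\pi}{\sin(\pi a)}.
\]

\begin{proof}[Proof of Theorem B]
We divide the proof into four steps.
\vskip.2cm\noindent
\underline{\it Two divergence identities.}
The spinors $c_1\xi,c_2\xi$ form an orthonormal basis of $\mathbb S_-$, so $|n|=1$. Locally $\xi=(e^{i\vartheta},0)$, so that $|D\xi|=|\nabla\vartheta|=|\nabla\xi|$. The same holds for $\eta$. Hence $\dv P=\dv Q=0$ on $\cO$. Define
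\[
H=\frac{g^\alpha}{\alpha}+\frac{f^\beta}{\beta},\qquad \ell=\log H,\qquad \tau=\frac{g^\alpha}{\alpha\,H},\qquad \varpi=\tau^a(1-\tau)^b,
\]
\[
Y=\alpha\,Q-\beta\,P,\qquad Z=\alpha\,B+\beta\,A=\frac{\alpha\,\beta\,H}{f\,g}.
\]
From \eqref{id1} and $f^2g^2=\alpha^a\beta^b\,\varpi\,H$ we obtain
\begin{equation}\label{grad2}
\nabla\ell=-\beta\,P-\tau\,Y,\qquad \nabla\tau=\tau\,(1-\tau)\,(Z\,n-Y),\qquad \varpi\,Z^2=4\,\kappa\,H,
\end{equation}
where $\kappa=2\,a^{a-2}\,b^{b-2}$. Since $\tau(1-\tau)\le\varpi$, a first consequence is
\begin{equation}\label{liouville}
-\Delta\ell=\tau\,(1-\tau)\,(Z\,n-Y)\cdot Y\le\kappa\,H .
\end{equation}
Since $\ell$ is $C^2$ on $\{H>0\}$, the inequality $-\Delta\ell\le\kappa H$ holds on this whole set. Now let
\[
\Phi(\tau)=\frac1{\mathsf b}\int_0^\tau y^{a-1}(1-y)^{b-1}\,dy,\qquad X=\beta\,P+\Phi(\tau)\,Y=\beta\,(1-\Phi)\,P+\alpha\,\Phi\, Q .
\]
The quotients $(1-\Phi(\tau))/f^2$ and $\Phi(\tau)/g^2$ are locally Lipschitz functions of $(f,g)\ne(0,0)$. By Lemma \ref{lm:id}, $X$ is locally Lipschitz on $\{H>0\}$. Setting $R=\sqrt\varpi\,|Y-Z\,n/2|$, we get from \eqref{grad2}
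\begin{equation}\label{div2}
\dv X=\frac{\varpi}{\mathsf b}\,(Z\,n-Y)\cdot Y=\frac{\kappa\,H-R^2}{\mathsf b}.
\end{equation}
Moreover $|\Phi(\tau)-\tau|\le C\,\varpi$, and therefore
\begin{equation}\label{resto2}
|X+\nabla\ell|=|\Phi(\tau)-\tau|\,|Y|\le C\,(R+\sqrt H).
\end{equation}
\underline{\it Integration.}
Fix $\ell_0<\max\ell$. Take a nondecreasing function $\omega$ which vanishes on $(-\infty,-1]$, equals $1$ on $[0,\infty)$ and has a Lipschitz square root. For $L>1$ set $\zeta(y)=\omega((y-\ell_0)/L)$. Since $H\to0$ at infinity, $\zeta(\ell)$ has compact support in $\{H>0\}$. Testing \eqref{liouville} with $\min\{1,(1+(\ell-\ell_0)/L)_+\}$, we get
\[
\int_{\{\ell_0-L<\ell<\ell_0\}}|\nabla\ell|^2\le L\,\kappa\int H,\qquad\mbox{hence}\qquad \int\frac{\zeta'(\ell)^2}{\zeta(\ell)}\,|\nabla\ell|^2=O\Big(\frac1L\Big).
\]
Next we test \eqref{div2} with $\zeta(\ell)$, and we use \eqref{resto2} and Young's inequality. For every $0<\varepsilon<1/\mathsf b$ this gives
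\begin{equation}\label{sopra}
\begin{split}
\int\zeta'(\ell)\,|\nabla\ell|^2&=\frac1{\mathsf b}\int\zeta(\ell)\,(\kappa H-R^2)+\int\zeta'(\ell)\,\nabla\ell\cdot(X+\nabla\ell)\\
&\le\Big(\frac\kappa{\mathsf b}+\varepsilon\Big)\int H+O\Big(\frac1{\varepsilon\, L}\Big).
\end{split}
\end{equation}
\underline{\it A capacity estimate.}
Let $r>2/\alpha$. Since $2\beta/\alpha\ge\beta/2$, Lemma \ref{lm:reg} gives $H^r\in L^1$. Thus $|\{\ell>\ell_0-L\}|\le C\,e^{rL}$. The function $\int_{-\infty}^{\ell}\sqrt{\zeta'}$ vanishes outside this set and equals $\sqrt L\int\sqrt{\omega'}$ on $\{\ell\ge\ell_0\}$. The P\'olya--Szeg\H{o} inequality and the formula for the capacity of an annulus give
\[
\int\zeta'(\ell)\,|\nabla\ell|^2\ge\frac{4\,\pi\,L}{r\,L+C'}\,\Big(\int\sqrt{\omega'}\Big)^2 .
\]
We combine this with \eqref{sopra} and let $L\to\infty$. Then we let $\varepsilon\to0$, $r\to2/\alpha$ and $\int\sqrt{\omega'}\to1$. The result is $\kappa\int H\ge2\,\pi\,\alpha\,\mathsf b$. By \eqref{azione} we have $\cS^2=2\int H$, so
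\[
\cS^2\ge\frac{4\,\pi\,\alpha\,\mathsf b}{\kappa}=4\,\pi\,\mathsf b\;a^b\,b^{1+a}.
\]
This is the claimed bound when $b\le a$. For $a\le b$, the roles of $a$ and $b$ are exchanged.
\vskip.2cm\noindent
\underline{\it Sharpness and conclusion.}
We use that, for $\gamma\in\{a,b\}$,
\[
\int_{\R^2}\frac{dz}{(1+|z|^{2/\gamma})^{2}}=\pi\,\gamma\,(1-\gamma)\,\mathsf b,\qquad \int_{\R^2}\frac{|z|^{2/\gamma}\,dz}{(1+|z|^{2/\gamma})^{2}}=\pi\,\gamma^2\,\mathsf b,
\]
together with $(1+b)\,q=2$. For $u=(1+|z|^\alpha)^{-b}$ we have $2\,|\bar\partial u|=b\,\alpha\,|z|^{\alpha-1}(1+|z|^\alpha)^{-1-b}$, and the squared quotient equals $4\pi\mathsf b\,a^b\,b^{1+a}$. For $u=\bar z\,(1+|z|^\beta)^{-b}$ we have $\bar\partial u=(1+|z|^\beta)^{-1-b}$, and the squared quotient equals $4\pi\mathsf b\,a^{1+b}\,b^{a}$. So the constant is sharp.

Finally, let $\varphi=(u,v)$ be $\C^2$-valued. Then $|D\varphi|^2=4\,|\bar\partial u|^2+4\,|\bar\partial\bar v|^2$. Since $q<2<q^*$, Minkowski's inequality and its reverse form give
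\[
\cS^2\,\|\varphi\|_{q^*}^2\le\cS^2\,\big(\|u\|_{q^*}^2+\|v\|_{q^*}^2\big)\le\|2\,\bar\partial u\|_q^2+\|2\,\bar\partial\bar v\|_q^2\le\|D\varphi\|_q^2.\qedhere
\]
\end{proof}

\section{The three-dimensional case}\label{sec:3d}

In this section $N=3$ and $\alpha=\beta=3$, so the optimal potentials are $V=g$ and $W=f$. A direct computation shows that, for a unit spinor $\xi_0$,
\begin{equation}\label{modello}
\varphi_0=\frac{3\,\xi_0}{1+|x|^3},\qquad \chi_0=-\frac{3\,c(x)\,\xi_0}{1+|x|^3}
\end{equation}
solve \eqref{EL}, and that $\int|\varphi_0|^3=\int|\chi_0|^3=18\,\pi$. Hence $\cS^3\le18\,\pi$. We must prove the reverse inequality.

\subsection{Preliminary results}
We will use the following functions of $t\in\R$:
\[
s=\frac1{\cosh t},\qquad T=\tanh t,\qquad S=\tanh\frac{3\,t}2,\qquad w=s^3,\qquad m=\frac{3\,\pi}8\,(1-S^2).
\]
Both $w$ and $m$ have integral $\pi/2$. For a parameter $\theta\in[5/8,3/4]$, we set
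\[
\Gamma(t)=\int_0^t(m-w),\qquad h=3\,\theta\,\Gamma,\qquad k=-\frac3{16}\,T\,s^5,\qquad F_\pm=s\,(1\pm T)\pm h,
\]
\[
E=\frac34\,s^3-\frac94\,s\,(S-T)^2+h'+\frac32\,S\,h,\qquad J=-3\,s\,(S-T)^2+h'+3\,S\,h .
\]
The next lemma is proved in the Appendix.

\begin{lm}\label{lm:unavar}
For all $t\in\R$ and $\theta\in[5/8,3/4]$ we have $3\pi/16\le m/w\le3\pi/8$. Moreover $F_\pm>0$, $E>0$ and
\begin{equation}\label{C12}
J+k'+2\,S\,k>\frac23\,k^2\Big(\frac1{F_+}+\frac1{F_-}\Big),\qquad J-3\,S\,k>\frac{(k'+3\,S\,k)^2}{4\,E}.
\end{equation}
\end{lm}

We also need a bound which controls both the zero set of $\Psi$ and its behaviour at infinity.

\begin{lm}\label{lm:apriori}
We have $\displaystyle\int_{\{\Psi\neq0\}}\frac{|\nabla\Psi|^2}{|\Psi|}<\infty$.
\end{lm}

\begin{proof}
By \eqref{EL} we have $|D\Psi|\le|\Psi|^2$ and $|\Delta\Psi|\le C\,|\Psi|\,|\nabla\Psi|$. Let $\nu$ be a unit vector. Writing $D$ in an orthonormal basis which contains $\nu$, we get
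\[
|\partial_\nu\Psi|\le|D\Psi|+\sqrt2\,\big(|\nabla\Psi|^2-|\partial_\nu\Psi|^2\big)^{1/2}.
\]
Choosing $\nu$ parallel to $\nabla|\Psi|$, we deduce
\[
|\nabla\Psi|^2\le2\,|\Psi|^4+5\,\big(|\nabla\Psi|^2-|\nabla|\Psi||^2\big).
\]
The function $\zeta(r)=(r-\varepsilon)_+/r^2$ satisfies $r\,\zeta'\ge-\zeta$, and $\zeta(|\Psi|)$ has compact support. Multiplying $-\Delta\Psi$ by $\zeta(|\Psi|)\,\Psi$ and integrating by parts, we find
\[
\int\zeta(|\Psi|)\,\big(|\nabla\Psi|^2-|\nabla|\Psi||^2\big)\le C\int\zeta(|\Psi|)\,|\Psi|^2\,|\nabla\Psi| .
\]
These two inequalities and Young's inequality give $\int\zeta(|\Psi|)\,|\nabla\Psi|^2\le C\int|\Psi|^3$. Now let $\varepsilon\to0$.
\end{proof}

\subsection{A divergence identity}
On $\cO$ we evaluate all the functions above at $t=\log(g/f)$. We set
\[
\rho=\frac{f^3+g^3}{3\,f\,g},\qquad U=\rho\,s=\frac23\,\frac{f^3+g^3}{f^2+g^2},\qquad \gamma=\langle\xi,\eta\rangle,\qquad e=\nabla t-\rho\,n .
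\]
Thus $\frac32U$ is the mean of the two optimal potentials, with weights $|\chi|^2$ and $|\varphi|^2$. For the pair \eqref{modello} we have $t=\log|x|$, $\rho=1/|x|$, $U=2/(1+|x|^2)$, $\gamma=0$ and $e=0$. In general,
\begin{equation}\label{AB}
A=\frac32\,\rho\,(1+S),\qquad B=\frac32\,\rho\,(1-S),\qquad \rho^3\,w=U^3,\qquad \rho^3\,m=\frac\pi{18}\,(f^3+g^3).
\end{equation}
Since $\xi,c_1\xi,c_2\xi,c_3\xi$ is an orthonormal basis of $\C^2$, we have $\gamma^2+|n|^2=1$.

Write $\partial_i\xi=\sum_j\Xi_{ij}\,c_j\xi$. Then $D\xi=-(\operatorname{tr}\Xi)\,\xi+\sum\varepsilon_{ijk}\,\Xi_{ij}\,c_k\xi$. So $\operatorname{tr}\Xi=-A\,\gamma$ and $P_k=\sum\varepsilon_{ijk}\,\Xi_{ij}$. This means that
\begin{equation}\label{Xi}
\Xi_{ij}=-\frac{A\,\gamma}3\,\delta_{ij}+\frac12\sum_k\varepsilon_{ijk}\,P_k+M_{ij},
\end{equation}
with $M$ symmetric and traceless. We define $\Xi'$ and $M'$ in the same way for $\eta$, with $B,Q$ in place of $A,P$. Then \eqref{id2} becomes
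\begin{equation}\label{bochner}
\dv P=\frac12\,|P|^2+\frac23\,A^2\gamma^2-|M|^2,\qquad \dv Q=\frac12\,|Q|^2+\frac23\,B^2\gamma^2-|M'|^2 .
\end{equation}
Moreover $\nabla\gamma=(\Xi'-\Xi)\,n$, which gives
\begin{equation}\label{gamma}
n\cdot\nabla\gamma=\rho\,S\,\gamma\,|n|^2+n\cdot(M'-M)\,n .
\end{equation}

\begin{prop}\label{prop:div}
Let $\theta\in[5/8,3/4]$ and
\[
X=-\rho\,F_-\,P-\rho\,F_+\,Q+\rho^2\,(h+k\,\gamma^2)\,n .
\]
On $\cO$ we have
\begin{equation}\label{div3}
\dv X=\frac{|\nabla U|^2}{U}-3\,(1-\theta)\,U^3-\frac{\theta\,\pi}{6}\,(f^3+g^3)+R,
\end{equation}
where $R\ge0$, and $R$ vanishes only at points where $\gamma$, $e$, $M$ and $M'$ all vanish.
\end{prop}

\begin{proof}
Set $\Sigma=(P+Q)/2$ and $\Theta=(Q-P)/2$. By \eqref{id1} and \eqref{AB},
\[
\nabla t=3\,\rho\,n-2\,\Theta,\qquad \nabla\log(f\,g)=-3\,\rho\,S\,n-2\,\Sigma .
\]
Since $\rho=\frac23\sqrt{f\,g}\,\cosh(3t/2)$, it follows that
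\begin{equation}\label{grad3}
\Theta=\rho\,n-\frac e2,\qquad \nabla t=\Theta+\frac32\,e,\qquad \nabla\log\rho=-\Sigma+\frac32\,S\,e .
\end{equation}
The last identity in \eqref{id1} gives $\dv n=2\,\Sigma\cdot n-3\,\rho\,S\,\gamma^2$. Thus
\begin{equation}\label{divn}
\dv(\rho^2\,n)=3\,S\,\rho^2\,(n\cdot e-\rho\,\gamma^2).
\end{equation}
We split $X=X_0+X_1+X_2$, where
\[
X_0=-U\,\big[(1-T)\,P+(1+T)\,Q\big],\qquad X_1=h\,\rho\,(P-Q+\rho\,n),\qquad X_2=k\,\gamma^2\rho^2\,n .
\]
\underline{\it The field $X_0$.}
Let $Z=\Sigma+T\,\Theta$. Then $X_0=-2\,U\,Z$, and \eqref{grad3} gives $\nabla\log U=-Z+\frac32\,(S-T)\,e$. We have
\[
\frac{1-T}2\,|P|^2+\frac{1+T}2\,|Q|^2=|Z|^2+s^2\,|\Theta|^2,
\]
\[
\frac23\,\big[(1-T)\,A^2+(1+T)\,B^2\big]=3\,\rho^2\,\big[s^2+(S-T)^2\big].
\]
Therefore, by \eqref{bochner},
\[
\begin{split}
\frac{\dv X_0}{U}={}&-\big(2\,Z\cdot\nabla\log U+|Z|^2\big)-s^2\,\big(2\,\nabla t\cdot\Theta+|\Theta|^2\big)\\
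&-3\,\rho^2\,\big[s^2+(S-T)^2\big]\,\gamma^2+(1-T)\,|M|^2+(1+T)\,|M'|^2 .
\end{split}
\]
The first bracket equals $\frac94\,(S-T)^2|e|^2-|\nabla\log U|^2$. By \eqref{grad3}, the second equals $3\,\rho^2|n|^2-\frac34\,|e|^2$. Since $|n|^2+\gamma^2=1$, we obtain
\begin{equation}\label{X0}
\begin{split}
\dv X_0={}&\frac{|\nabla U|^2}U-3\,\rho^3w+\rho\,\Big[\frac34\,s^3-\frac94\,s\,(S-T)^2\Big]\,|e|^2-3\,\rho^3s\,(S-T)^2\gamma^2\\
&+\rho\,s\,\big[(1-T)\,|M|^2+(1+T)\,|M'|^2\big].
\end{split}
\end{equation}
\underline{\it The field $X_1$.}
We have $|P|^2-|Q|^2=-4\,\Sigma\cdot\Theta$ and $A^2-B^2=9\,\rho^2S$. Hence \eqref{bochner} and \eqref{grad3} give
\[
\dv\big(\rho\,(P-Q)\big)=\rho\,\big[-3\,S\,e\cdot\Theta+6\,S\,\rho^2\gamma^2+|M'|^2-|M|^2\big].
\]
Moreover $P-Q+\rho\,n=e-\rho\,n$, and its scalar product with $\nabla t$ is $|e|^2-\rho^2+\rho^2\gamma^2$. Together with \eqref{divn}, this yields
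\begin{equation}\label{X1}
\dv X_1=-h'\rho^3+\rho\,\Big(h'+\frac32\,S\,h\Big)\,|e|^2+\rho^3\,(h'+3\,S\,h)\,\gamma^2+\rho\,h\,\big(|M'|^2-|M|^2\big).
\end{equation}
\underline{\it The field $X_2$.}
From \eqref{gamma} and \eqref{divn} we get
\begin{equation}\label{X2}
\begin{split}
\dv X_2={}&\rho^3\gamma^2\,\big[(k'+2\,S\,k)\,|n|^2-3\,S\,k\,\gamma^2\big]\\
&+\rho^2\,(k'+3\,S\,k)\,\gamma^2\,n\cdot e+2\,\rho^2\,k\,\gamma\;n\cdot(M'-M)\,n .
\end{split}
\end{equation}
\underline{\it Conclusion.}
We add \eqref{X0}, \eqref{X1} and \eqref{X2}, and we use $h'=3\theta\,(m-w)$ and \eqref{AB}. This gives \eqref{div3} with
\[
\begin{split}
R={}&\rho\,\big[E\,|e|^2+F_-\,|M|^2+F_+\,|M'|^2\big]+\rho^3\gamma^2\,\big[(J+k'+2Sk)\,|n|^2+(J-3Sk)\,\gamma^2\big]\\
&+\rho^2\,(k'+3Sk)\,\gamma^2\,n\cdot e+2\,\rho^2\,k\,\gamma\;n\cdot(M'-M)\,n .
\end{split}
\]
A traceless symmetric $3\times3$ matrix satisfies $|n\cdot Mn|\le\sqrt{2/3}\,|M|\,|n|^2$. Minimizing over $e$, $M$ and $M'$, and using $|n|\le1$, we get
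\[
\frac R{\rho^3}\ge\gamma^2\,|n|^2\,\Big[J+k'+2Sk-\frac23\,k^2\Big(\frac1{F_+}+\frac1{F_-}\Big)\Big]+\gamma^4\,\Big[J-3Sk-\frac{(k'+3Sk)^2}{4\,E}\Big].
\]
By Lemma \ref{lm:unavar}, the right-hand side is positive unless $\gamma=0$. If $\gamma=0$, only the first bracket in $R$ remains, and it is positive unless $e$, $M$ and $M'$ vanish.
\end{proof}

\subsection{The sharp constant}
We can now prove the inequality in Theorem A.

\begin{prop}\label{prop:cost}
We have $\cS^3=18\,\pi$. Moreover, for every extremal pair, $\Psi$ has no zeros and $\gamma$, $e$, $M$, $M'$ vanish on $\cO$.
\end{prop}

\begin{proof}
We first integrate \eqref{div3}. Write $X=k_1\,f^2P+k_2\,g^2Q+k_3\,f\,g\,n$. Near $f=0$, each of $F_+$, $F_-$, $h$, $k$ is a smooth function of $y=f/g$, vanishing at $y=0$ to order at least $1$, $3$, $3$, $5$ respectively. For $h$, this follows from
\[
\Gamma=\int_0^y\Big[\frac{8\,r^2}{(1+r^2)^3}-\frac{3\,\pi}2\,\frac{r^2}{(1+r^3)^2}\Big]\,dr.
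\]
The symmetric statement holds near $g=0$. Since $f\,g\,\gamma=\langle\varphi,\chi\rangle$, we see that $k_1,k_2,k_3$ are locally Lipschitz functions of $\Psi\in\C^4\setminus\{0\}$. They are homogeneous of degrees $-1$, $-1$ and $0$. Also, $|\Psi|^2\le C\,|\nabla\Psi|$ by \eqref{EL}. Hence, by Lemma \ref{lm:id}, $X$ is locally Lipschitz on $\{\Psi\ne0\}$ and $|X|\le C\,|\nabla\Psi|$.

Let $\zeta_L=\min\{1,(2+L^{-1}\log|\Psi|)_+\}$. This function has compact support in $\{\Psi\ne0\}$ and increases to $1$ on that set as $L\to\infty$. By Lemma \ref{lm:apriori},
\[
\Big|\int\zeta_L\,\dv X\Big|\le\frac CL\int\frac{|\nabla\Psi|^2}{|\Psi|}\longrightarrow0 .
\]
Set
\[
\mathsf u=\frac1{2\,\pi^2}\int U^3,\qquad \mathsf v=\frac1{36\,\pi}\int(f^3+g^3)=\frac{\cS^3}{18\,\pi}.
\]
By monotone convergence, \eqref{div3} gives
\[
\int\frac{|\nabla U|^2}U+\int R=6\,\pi^2\,\big[(1-\theta)\,\mathsf u+\theta\,\mathsf v\big].
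\]
The functions $(\sqrt U-\varepsilon)_+$ are Lipschitz with compact support. So we may apply to $\sqrt U$ the sharp Sobolev inequality \cite{Au,Ta}
\begin{equation}\label{AT}
\int_{\R^3}|\nabla u|^2\ge\frac34\,(2\,\pi^2)^{2/3}\,\|u\|_6^2 .
\end{equation}
For every $\theta\in[5/8,3/4]$ we thus obtain
\begin{equation}\label{famiglia}
\mathsf u^{1/3}+\frac1{6\,\pi^2}\int R\le(1-\theta)\,\mathsf u+\theta\,\mathsf v .
\end{equation}

We now choose $\theta$. Write $\mathsf v=z^3\,\mathsf u$. By \eqref{AB}, $z^3$ is an average of $m/w$, so Lemma \ref{lm:unavar} gives $0.8\le z\le1.1$. Observe that
\[
z^2-\big[1-\theta+\theta\,z^3\big]=(z-1)\,\big[1+z-\theta\,(1+z+z^2)\big].
\]
If $z\ge1$ we take $\theta=5/8$, and the last bracket is $(3+3z-5z^2)/8>0$. If $z<1$ we take $\theta=3/4$, and it is $(1+z-3z^2)/4<0$. In both cases $1-\theta+\theta z^3\le z^2$. Then \eqref{famiglia} yields
\[
\mathsf u^{1/3}+\frac1{6\,\pi^2}\int R\le\mathsf u\,z^2=\mathsf u^{1/3}\,\mathsf v^{2/3}.
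\]
Hence $\mathsf v\ge1$, that is $\cS^3\ge18\,\pi$. The opposite inequality was given by \eqref{modello}, so $\mathsf v=1$.

Consequently $R=0$ on $\cO$, and $\sqrt U$ realizes equality in \eqref{AT}. The nonnegative extremals of \eqref{AT} are positive everywhere, so $\Psi$ has no zeros. The last assertion follows from Proposition \ref{prop:div}.
\end{proof}

\subsection{Extremals and optimal potentials}

\begin{proof}[End of the proof of Theorem A]
The first function in \eqref{estremali} is extremal, by \eqref{modello} and scaling. The other two are obtained from it by translations and the Kelvin transform
\[
\varphi\mapsto|x|^{-3}\,c(x)\,\varphi(x/|x|^2),
\]
which preserves both $\|\varphi\|_3$ and $\|D\varphi\|_{3/2}$.

Conversely, a nonzero extremal is a multiple of the first component of an extremal pair $(\varphi,\chi)$. By Proposition \ref{prop:cost}, the functions
\[
\phi=\frac{\varphi}{\sqrt{f^3+g^3}},\qquad \psi=\frac{\chi}{\sqrt{f^3+g^3}}
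\]
are $C^2$ on $\R^3$, and $\cO$ is dense. Since $e=0$, we have $\Theta=\nabla t$ and $\nabla\log U=-\Sigma-T\,\nabla t$. Hence
\[
P=\nabla\log\frac{1-T}U=2\,\nabla\log|\phi|,\qquad Q=\nabla\log\frac{1+T}U=2\,\nabla\log|\psi| .
\]
As $\gamma=0$ and $M=0$, formula \eqref{Xi} reads $\partial_i\xi=-\frac12\,(c_i\,c(P)+P_i)\,\xi$. Therefore $\partial_i\phi=-\frac12\,c_i\,c(P)\,\phi$ on $\cO$. Setting $\phi_1=-\frac13\,D\phi$, we obtain on all of $\R^3$
\[
\partial_i\phi=c_i\,\phi_1,\qquad \langle\phi,\phi_1\rangle=0 .
\]
The symmetry of second derivatives gives $c_i\,\partial_i\phi_1=-c_j\,\partial_j\phi_1$ whenever $i\ne j$. With three indices, this forces $\phi_1$ to be constant. So $\phi=\phi_0+c(x)\,\phi_1$ with $\langle\phi_0,\phi_1\rangle=0$.

Thus $\phi$ is either a nonzero constant or of the form $c(x-x_0)\,\phi_1$. The same alternative holds for $\psi$, with a point $x_1$. Finally, by definition,
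\[
\varphi=\frac{\phi}{|\phi|^3+|\psi|^3}.
\]
Since $\varphi\in L^3$, the functions $\phi$ and $\psi$ cannot both be constant, and they cannot vanish at the same point. The three remaining cases are those in \eqref{estremali}.
\end{proof}

\begin{proof}[Proof of Theorem C]
If $(\varphi,\chi)$ solves \eqref{lin}, then $\varphi=K(V\chi)$ and $\chi=K(W\varphi)$. By the symmetry of $K$ we have $\int V|\chi|^2=\int W|\varphi|^2$, and this number is positive for a nontrivial solution. Since $W^{1/2}KV^{1/2}$ maps $V^{1/2}\chi$ to $W^{1/2}\varphi$, we get $\mathcal N(V,W)\ge1$. The inequality and the convergence statement now follow from Proposition \ref{prop:pot} and Theorem A. The example is given by \eqref{modello}.
\end{proof}

\appendix

\section{Inequalities in one variable}

We prove Lemma \ref{lm:unavar}. The functions $S,T,h,k$ are odd, and $t\mapsto-t$ exchanges $F_+$ and $F_-$. So it suffices to consider $t\ge0$. Set
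\[
\delta=1-s,\qquad \nu=2+s\,\delta,\qquad \Pi=(2-s)\,\nu=4-3\,s^2+s^3=2+3\,\delta-\delta^3 .
\]
We use the formulas
\[
\cosh\frac{3t}2=(2\cosh t-1)\cosh\frac t2,\qquad \sinh\frac{3t}2=(2\cosh t+1)\sinh\frac t2,\qquad \tanh\frac t2=\frac{T}{1+s}.
\]
They give
\begin{equation}\label{formule}
S-T=\frac{T\,s^2}\nu,\qquad S\,T=\frac{\nu\,\delta\,(2+s)}\Pi,\qquad 1-S^2=\frac{2\,s^3}\Pi,\qquad \frac mw=\frac{3\,\pi}{4\,\Pi}.
\end{equation}
As $t$ goes from $0$ to $\infty$, $\Pi$ increases from $2$ to $4$. This proves the bounds on $m/w$. Since $\nu\ge2$, we also have
\begin{equation}\label{ST}
0\le S-T\le\frac12\,T\,s^2,\qquad T^2s^2\le\frac14 .
\end{equation}

\begin{lm}\label{lm:Gamma}
For $t\ge0$ we have
\[
0\le\Gamma\le\frac{s^3}7\qquad\mbox{and}\qquad \Lambda:=\Gamma'+3\,S\,\Gamma\ge\frac3{20}\,s^5 .
\]
\end{lm}

\begin{proof}
The ratio $m/w$ is decreasing and $\Gamma(0)=\Gamma(\infty)=0$, so $\Gamma\ge0$. Next, $\Pi=1+3T^2+s^3\le2\,(1+T^2)$ and $3\pi/8\ge8/7$. Hence
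\[
\frac mw\ge\frac8{7\,(1+T^2)}\ge1-\frac37\,T ,
\]
where the last inequality is equivalent to $(1-T)(1+4T-3T^2)\ge0$. It follows that
\[
\Gamma=\int_t^\infty(w-m)\le\frac37\int_t^\infty T\,s^3=\frac{s^3}7 .
\]
For the bound on $\Lambda$, we use $w'=-3\,T\,w$, $m'=-3\,S\,m$ and $S'=\frac32\,(1-S^2)$. For $t>0$ we get
\[
-\frac{S^2}{s^3}\,\Big(\frac\Lambda S\Big)'=3\,S\,(S-T)+\frac32\,\Big(\frac mw-1\Big)(1-S^2),\qquad -\frac{S^2}{s^3}\,\Big(\frac{s^5}S\Big)'=s^2\,\Big[5\,S\,T+\frac32\,(1-S^2)\Big].
\]
By \eqref{formule}, this gives
\[
\mathcal I:=-\frac{\Pi\,S^2}{s^5}\,\bigg(\frac{\Lambda-\frac3{20}\,s^5}{S}\bigg)'=\Big(\frac32-\frac34\,s\,\delta\Big)\,\delta\,(2+s)+3\,s\,\Big(\frac mw-1\Big)-\frac9{20}\,s^3 .
\]
Since $3\pi/4\ge7/3$ and $\Pi\le2+3\delta$, we have $m/w\ge\frac76-\frac74\,\delta$. Also, $\frac s2-\frac9{20}\,s^3\ge\frac9{20}\,s\,(1+s)\,\delta$ and $s\,(2+s)\le3$. Thus
\[
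\mathcal I\ge\delta\,\Big[\frac32\,(2+s)-\frac94\,\delta-\frac{21}4\,s+\frac9{20}\,s\,(1+s)\Big]=\frac{3\,\delta}{20}\,\big(1+\delta+3\,\delta^2\big)\ge0 .
\]
So $(\Lambda-\frac3{20}s^5)/S$ is nonincreasing on $(0,\infty)$. It tends to $0$ at infinity, hence it is nonnegative.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:unavar}]
Let $t\ge0$. By Lemma \ref{lm:Gamma} and $5/8\le\theta\le3/4$, we have
\[
0\le h\le\frac9{28}\,s^3,\qquad h'+3\,S\,h\ge\frac9{32}\,s^5 .
\]
Since $s\,(1-T)\ge s^3/2$, we get $F_-\ge\frac5{28}\,s^3$ and $F_+\ge s^3$. In particular $1/F_++1/F_-\le7/s^3$. Using \eqref{ST}, we also find
\[
E\ge\Big(\frac34-\frac9{64}-\frac{27}{56}\Big)\,s^3>\frac{s^3}8,\qquad J\ge\Big(\frac9{32}-\frac34\,T^2\Big)\,s^5 .
\]
We have $k'=\frac3{16}\,(6\,T^2-1)\,s^5$. By \eqref{ST},
\[
k'+2\,S\,k=\frac3{16}\,(6\,T^2-2\,S\,T-1)\,s^5\ge\frac3{16}\,\Big(4\,T^2-\frac54\Big)\,s^5 .
\]
Therefore
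\[
J+k'+2\,S\,k\ge\frac3{64}\,s^5>\frac{21}{512}\,s^5\ge\frac{21}{128}\,T^2\,s^7\ge\frac23\,k^2\Big(\frac1{F_+}+\frac1{F_-}\Big),
\]
which is the first inequality in \eqref{C12}.

For the second, $T^2\le S\,T\le\frac32\,T^2$ gives
\[
|k'+3\,S\,k|=\frac3{16}\,|6\,T^2-3\,S\,T-1|\,s^5\le\frac38\,s^5,\qquad -3\,S\,k\ge\frac9{16}\,T^2s^5 .
\]
Hence
\[
J-3\,S\,k\ge\Big(\frac3{32}+\frac3{16}\,s^2\Big)\,s^5\ge\frac9{32}\,s^7>\frac{(k'+3\,S\,k)^2}{4\,E}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AQ} H. Ammari, J. Qiu, The concentration conjecture for Dirac--Coulomb operators, preprint (2026), arXiv:2610.28193.

\bibitem{Au} T. Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev, J. Differential Geom., {\bf 11} (1976), 573--598.

\bibitem{Ba} C. B\"ar, Lower eigenvalue estimates for Dirac operators, Math. Ann., {\bf 293} (1992), 39--46.

\bibitem{BB} L. Brasco, G. Buttazzo, Improved energy bounds for Schr\"odinger operators, Calc. Var. Partial Differential Equations, {\bf 53} (2015), 977--1014.

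\bibitem{BL} H. Brezis, E. H. Lieb, A relation between pointwise convergence of functions and convergence of functionals, Proc. Amer. Math. Soc., {\bf 88} (1983), 486--490.

\bibitem{BGRV} G. Buttazzo, A. Gerolin, B. Ruffini, B. Velichkov, Optimal potentials for Schr\"odinger operators, J. \'Ec. polytech. Math., {\bf 1} (2014), 71--100.

\bibitem{CFL} E. A. Carlen, R. L. Frank, E. H. Lieb, Stability estimates for the lowest eigenvalue of a Schr\"odinger operator, Geom. Funct. Anal., {\bf 24} (2014), 63--84.

\bibitem{DGPV} J. Dolbeault, D. Gontier, F. Pizzichillo, H. Van Den Bosch, Keller and Lieb--Thirring estimates of the eigenvalues in the gap of Dirac operators, Rev. Mat. Iberoam., {\bf 40} (2024), 649--692.

\bibitem{FLi} R. L. Frank, E. H. Lieb, Sharp constants in several inequalities on the Heisenberg group, Ann. of Math., {\bf 176} (2012), 349--381.

\bibitem{FL1} R. L. Frank, M. Loss, Which magnetic fields support a zero mode?, J. Reine Angew. Math., {\bf 788} (2022), 1--36.

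\bibitem{FL2} R. L. Frank, M. Loss, Existence of optimizers in a Sobolev inequality for vector fields, Ars Inveniendi Analytica (2022).

\bibitem{FL3} R. L. Frank, M. Loss, A sharp criterion for zero modes of the Dirac equation, arXiv:2201.03610.

\bibitem{GV} D. Gontier, H. Van Den Bosch, The Keller problem for the lowest positive eigenvalue of Dirac operators with Lorentz scalar potentials, preprint (2026), arXiv:2610.36240.

\bibitem{Hi} O. Hijazi, A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors, Comm. Math. Phys., {\bf 104} (1986), 151--162.

\bibitem{Li} E. H. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities, Ann. of Math., {\bf 118} (1983), 349--374.

\bibitem{LY} M. Loss, H.-T. Yau, Stability of Coulomb systems with magnetic fields III. Zero energy bound states of the Pauli operator, Comm. Math. Phys., {\bf 104} (1986), 283--290.

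\bibitem{So} S. Solimini, A note on compactness-type properties with respect to Lorentz norms of bounded subsets of a Sobolev space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, {\bf 12} (1995), 319--337.

\bibitem{Ta} G. Talenti, Best constant in Sobolev inequality, Ann. Mat. Pura Appl., {\bf 110} (1976), 353--372.

\bibitem{WZ} G. Wang, M. Zhang, Stability of spinorial Sobolev inequalities on $\mathbb S^n$, preprint (2025).

\end{thebibliography}

\end{document}
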